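# Anomalous exponents and scaling limit of self-repelling stable random walks in subcritical dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X_t,t\ge0)$ be an $\alpha$-stable random walk on $\mathbb Z^d$, $d\le3$, with self-intersection local time $I_t$. We study the exponential moments $\mathbb E[e^{-gI_t}]$ and the associated weakly self-avoiding walk when $\epsilon=2\alpha-d$ and $g$ are small and positive. We prove that $\mathbb E[e^{-gI_t}]\sim Ae^{\lambda_ct}t^{\gamma-1}$, with a universal exponent $\gamma=1+\epsilon/(4\alpha)+o(\epsilon)$. We also prove that the polymer of length $t$, divided by $t^{\gamma/\alpha}$, converges to a universal isotropic process which is not a Lévy process.

## 1. Introduction

Polymer models are one of the main reasons for studying how often a random path meets itself. In these models intersections are penalised, and below a critical dimension the penalty is expected to change both the size and the shape of the path. This paper proves that prediction for stable walks slightly below their critical dimension.

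### 1.1. Self-intersections and polymers

Let $(X_t,t\ge0)$ be a continuous time random walk on $\mathbb Z^d$, started at $0$, with jump rate 1 and jump law $\mu$. Set
$$l_t(x)=\int_0^t\mathbf 1_{X_s=x}\,ds,\qquad I_t=\sum_x l_t(x)^2 .$$
For an $\alpha$-stable walk, the critical dimension of $I_t$ is $2\alpha$. Castell, Laurent and Mélot [CLM] computed the logarithmic asymptotics of the positive exponential moments of $\sqrt{I_t}$ for $d<2\alpha$. The polymer models which motivate their work involve negative exponential moments. For $g>0$, put
$$c_t=\mathbb E[e^{-gI_t}],\qquad d\mathbb Q_t=c_t^{-1}e^{-gI_t}d\mathbb P,\qquad \chi(\lambda)=\int_0^\infty e^{-\lambda t}c_t\,dt .$$
By submultiplicativity, $\lambda_c=\lim t^{-1}\log c_t$ exists, and $\chi(\lambda)<\infty$ if and only if $\lambda>\lambda_c$. One expects that $c_t\approx e^{\lambda_ct}t^{\gamma-1}$ and that $|X_t|\approx t^\nu$ under $\mathbb Q_t$.

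- **Supercritical case ($d>2\alpha$).** Here $\gamma=1$, $\nu=1/\alpha$, and the scaling limit is the stable process. For discrete time models, see Hara and Slade [HS] when $\alpha=2$ and Heydenreich [He] when $\alpha<2$.
- **Critical case ($d=2\alpha$).** Logarithmic corrections appear. For $d=4$, the correction to $\chi$ was established by Bauerschmidt, Brydges and Slade [BBS].
- **Subcritical case ($d<2\alpha$).** For small $\epsilon=2\alpha-d$, the arguments of de Gennes [dG] and of Fisher, Ma and Nickel [FMN] predict universal exponents $\gamma=1+\epsilon/(4\alpha)+\cdots$ and $\nu=\gamma/\alpha$.

### 1.2. Main result

We make two assumptions.

**(H1)** $d\in\{1,2,3\}$ and $\alpha=(d+\epsilon)/2$ with $\epsilon>0$.

**(H2)** $\mu$ is symmetric, $\mu(x)>0$ for $x\neq0$, and $\mu(x)=c|x|^{-d-\alpha}(1+O(1/|x|))$ for some $c>0$.

**Theorem 1.** *There is $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, there exist a number $\gamma>1$ and a càdlàg process $(Y_s,s\in[0,1])$, depending only on $d$ and $\epsilon$, with the following properties. Set $\nu=\gamma/\alpha$. Under* **(H1–2)**, *there is $g_0(\mu)>0$ such that for $0<g<g_0(\mu)$ there are $A,B>0$ for which, as $t\to\infty$,*
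$$\mathbb E[e^{-gI_t}]\sim A\,e^{\lambda_ct}\,t^{\gamma-1},\tag{1}$$
$$\Big(\frac{X_{st}}{Bt^{\nu}},\ s\in[0,1]\Big)\text{ under }\mathbb Q_t\text{ converges in law to }Y\text{ in the }J_1\text{ topology.}\tag{2}$$
*The law of $Y$ is isotropic, and its increments are not stationary. Moreover, as $\epsilon\to0$,*
$$\gamma=1+\frac{\epsilon}{4\alpha}+o(\epsilon).\tag{3}$$

**Remark 2.** By (1), $\chi(\lambda)\sim A\,\Gamma(\gamma)(\lambda-\lambda_c)^{-\gamma}$ as $\lambda\downarrow\lambda_c$. The coupling $g$ is fixed as $t\to\infty$, and neither the exponents nor $Y$ depend on it. The smallness of $\epsilon$ and $g$ is essential to the proof.

### 1.3. Comments on the proof. Related work

The closest result is due to Slade [S]. For the walk generated by $-(-\Delta)^{\alpha/2}$, and $g$ of order $\epsilon$, he proved that
$$C^{-1}s^{-(1+\epsilon/(4\alpha)-C\epsilon^2)}\le\chi(\lambda_c+s)\le Cs^{-(1+\epsilon/(4\alpha)+C\epsilon^2)} .$$
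His error term is smaller than that of (3), but these bounds do not give the existence of $\gamma$, and they do not describe walks of fixed length. The critical two-point function was treated in [LSW]. Renormalisation group trajectories for related field theories were built in [BMS, MS], and an anomalous dimension was obtained for a hierarchical model in [ACG]. Self-avoiding scaling limits with anomalous exponents are known on the Sierpiński gasket [HH], and the diameter exponent $3/4$ on the honeycomb lattice has been announced in [O]. To my knowledge, neither (1) nor (2) was known for any model covered by Theorem 1.

The proof uses no field representation. We cut the path at its jumps of scale larger than $\rho$, and call the pieces *blobs*. Under the polymer weight, the blobs are independent up to a weak pair interaction. A blob of scale $L\rho$ is a chain of blobs of scale $\rho$, and this defines a renormalisation map.

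The main task is to show that this map forgets its initial condition. The laws of blobs do not contract in total variation, and the perturbation series cannot be summed absolutely. We therefore represent a first order variation by a one-blob term, a two-blob term, and a three-blob term. The last may depend in an arbitrary bounded, local way on all the other blobs. This class is preserved by the map, and the three-blob term contracts.

Several ideas come from elsewhere. Renormalising by a cutoff on the length of edges was used by Hutchcroft [Hu] for long-range percolation. The splitting into an unstable, a slow and a contracting part is the usual one [BMS, S]. Tuning by nested intervals goes back to Bleher and Sinai [BS]. Recovering time by counting small pieces is familiar from walks on fractals [HH].

Section 2 introduces blobs and chains. Section 3 proves the loss of memory. It relies on Propositions 6 and 8, whose proofs are given in Section 4. Section 5 constructs the exponents and $Y$, and Section 6 passes to fixed length.

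## 2. Preliminary results on chains of blobs

We first choose constants $\kappa,K_0,K$ depending only on $d$. Then we take $L$ large, then $\eta$ small, then $\epsilon$ small. We write $p=L^{-\alpha}$, and assume $\alpha\le8/5$ and $L^\epsilon\le2$.

The constants in $C,c,O(\cdot)$ do not depend on $L,\eta,\epsilon$. A subscript $L$ allows dependence on $L$. The constants $C_*,c_*$ may depend on all the parameters, but not on the scale.

### 2.1. Systems

Let $\varphi$ be the probability density on $\mathbb R^d$ proportional to $\exp(-\sqrt{1+|x|^2})$, and let $\varphi_r=r^{-d}\varphi(\cdot/r)$. Note that $|\nabla\varphi_r|\le\varphi_r/r$.

A *system* of mesh $a$ consists of the following data.

- A lattice $\Lambda=a_0\mathbb Z^d$ with $a_0\le a$. We write $\int dx$ for $a_0^d\sum_{x\in\Lambda}$.
- A measure $m$ on a space of *blobs*. A blob $v$ has endpoints $v^\pm\in\Lambda$, a compact support containing them, and a duration $t(v)>0$.
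- A symmetric interaction $U(v,v')\in[0,1]$, which vanishes when the supports are disjoint.
- Even jump kernels $J_r$ on $\Lambda$, for $r\ge1$, with $|J_r/\varphi_r-1|\le a/r$.

We require invariance under the translations of $\Lambda$. We also require invariance under a reversal map, which exchanges the endpoints of a blob and preserves its support, duration and interactions.

The *mass* of a translation invariant measure is always taken per unit volume: it is $a_0^{-d}$ times the measure of the objects having a chosen endpoint at $0$. In particular we set
$$\langle f\rangle=a_0^{-d}\int_{v^-=0}f\,dm,\qquad z=\langle1\rangle,\qquad\tau=\langle t\rangle .$$
For finite families $\omega,\omega'$ of blobs, $W(\omega)$ is the product of $1-U$ over the pairs in $\omega$, and $W(\omega,\omega')$ is the product over $\omega\times\omega'$.

For a compact set $S$, let $w(S)=\exp\sqrt{\operatorname{diam}S}$ and $w_L(S)=w(S/L)$. We write $w_L(x)$ for $w_L(\{0,x\})$. These weights are submultiplicative on intersecting sets. For a measure $\sigma$ on objects with a support, $\|\sigma\|$ and $\|\sigma\|_L$ are the masses of $w|\sigma|$ and $w_L|\sigma|$.

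We call a factor $U$ an *edge*, and put
$$\mathcal E_1=U(v,v')\,m^{\otimes2},\qquad\mathcal E_2=U(v,v')U(v,v'')\,m^{\otimes3}.$$
Let $\theta$ be the mass of $\mathcal E_1$. The *coupling* of the system is $u=\theta/z^4$.

The system is *admissible* if $|z-1|\le p^2$, $0<u\le\eta$, $a\le\eta$, and
$$\langle e^{\kappa\operatorname{diam}}\rangle\le2,\qquad\|\mathcal E_1\|\le Ku,\qquad\|\mathcal E_2\|\le Ku^2,\qquad\langle t^3\rangle\le K\tau^3.\tag{4}$$
It is *strongly admissible* if moreover (4) holds with $3/2$ and $K_0$ in place of $2$ and $K$.

### 2.2. The renormalisation map

A *chain* is a sequence $V=(v_1,\dots,v_N)$ of blobs, $N\ge1$, with labels $r_1,\dots,r_{N-1}\in[1,L]$. The *free measure* on chains is
$$\prod_{i\le N}m(dv_i)\prod_{i<N}\alpha r_i^{-\alpha-1}J_{r_i}(v_{i+1}^--v_i^+)\,dr_i .$$

The renormalised system is marked by a prime. Its blobs are the chains, shrunk in space by the factor $L$. Their endpoints come from $v_1^-$ and $v_N^+$, their supports are unions, and their durations are sums. We set
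$$m'=pL^{-d}\,W(V)\times\text{free measure},\qquad U'(V,V')=1-W(V,V'),\qquad J'_r(x)=L^dJ_{Lr}(Lx).$$
The new mesh is $a/L$.

A subscript $k$ refers to the $k$-th iterate, or *level* $k$. A blob of level $k$ is a chain of blobs of level $k-j$, with labels in $[1,L^j]$. These blobs are its *descendants of depth $j$*.

### 2.3. Estimates for free chains

Let $\pi$ be the image of $\langle\cdot\rangle$ under $v^+-v^-$. It is even. Define
$$J=\int_1^L\alpha r^{-\alpha-1}J_r\,dr,\quad G=\sum_{n\ge0}J*(\pi*J)^{*n},\quad\mathbf H=\delta_0+G*\pi,\quad\mathsf B=G*G(0).$$
The total mass of $\mathbf H$ is $H=(1-z\int J)^{-1}$. For an admissible system, $\int J=1-p+O(a)$, so $pH=1+O(p)$ and $\int G=H+O(1)$.

An *inner segment* is a piece of free chain which begins and ends with a jump. Its kernel is $G$. An *outer segment* is a sequence, possibly empty, of pairs (jump, blob). Its kernel is $\mathbf H$.

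The constants in the next two lemmas do not depend on $\kappa$ or $K$, once $L$ is large.

**Lemma 3.** *For an admissible system:*

1. *There is $\kappa_1>0$ such that a free chain or segment with $n$ jumps, normalised to be a probability, satisfies $\mathbb E[e^{\kappa_1\operatorname{diam}/L}]\le Ce^{pn/4}$.*
2. *With the weight $w_L$, the segments issued from a point have total measure at most $C/p$, and the inner segments between two given points have density at most $C$.*
3. *For $h\in\Lambda$, $\int w_L(x)|\mathbf H(dx+h)-\mathbf H(dx)|\le Cp^{-2/5}(1+|h|)w_L(h)$.*
4. *$|G*G(h)-\mathsf B|\le C(1+|h|)$, and $c\log L\le\mathsf B\le C\log L$.*

*Proof.* The displacements of the jumps and blobs are independent and symmetric. For $|\zeta|\le\kappa_2/L$ with $\kappa_2$ small, the moment generating function of one jump plus one blob is at most
$$1+C\kappa_2^2p+C(\kappa)L^{-2}\le e^{p/4}.$$
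Doob's inequality then controls the maximal displacement. The largest diameter $\Delta$ of a blob satisfies $\mathbb E[e^{\Delta/L}]\le e+(n+1)C(\kappa)L^{-2}$. The Cauchy–Schwarz inequality gives 1.

The segments with $n$ jumps have measure at most $Ce^{-3pn/4}$. Their largest label $r_*$ satisfies
$$\mathbb E[r_*^{-q}]\le C(q)\,(n\wedge p^{-1})^{-q/\alpha}.$$
Conditioning on everything except the jump with label $r_*$, we see that the displacement has density at most $C(n\wedge p^{-1})^{-d/\alpha}$.

The first half of 2 follows from 1. For the second, the case $n=1$ is immediate. If $n\ge2$, split the segment into two halves and bound its weight by the sum of the squares of their weights. Use 1 on the weighted half and the density bound on the other. The sum over $n$ is bounded since $d>\alpha$.

For $r\le L$, the function $J_r(\cdot+h)-J_r$ has weighted $L^1$ norm at most $Cr^{-1}(1+|h|)w_L(h)$, and supremum at most $Cr^{-d-1}(1+|h|)$. Apply this to the jump with label $r_*$, using 1 and Cauchy–Schwarz for the weight of the other steps. Then 3 and the two upper bounds in 4 follow from
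$$\sum_ne^{-pn/2}(n\wedge p^{-1})^{-1/\alpha}\le Cp^{-2/5},$$
$$\sum_nne^{-pn/2}(n\wedge p^{-1})^{-(d+1)/\alpha}\le C,\qquad\sum_nne^{-pn/2}(n\wedge p^{-1})^{-d/\alpha}\le C\log L .$$
Finally, $|\hat G|=|\hat J/(1-\hat\pi\hat J)|\ge c|\xi|^{-\alpha}$ for $1/L\le|\xi|\le c$. Parseval's formula and $2\alpha\ge d$ give $\mathsf B\ge c\log L$. ∎

A *link* is an ordered pair of points of $\Lambda$. Each blob defines one. A *cluster* is a translation invariant measure on objects made of a few links and a support containing them; $\mathcal E_1$ and $\mathcal E_2$ are examples.

A *diagram* is built from clusters as follows. Distribute all their links into $n$ nonempty ordered lists. Join consecutive links of a list by inner segments, and add an outer segment at both ends of each list. Multiply by $(pL^{-d})^n$ and shrink by $L$. We only use diagrams with at most seven links.

**Lemma 4.** *A connected diagram with $n$ lists and clusters $\sigma_1,\dots,\sigma_b$ has norm at most $Cp^{\,n-b-1}\prod_i\|\sigma_i\|_L$.*

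*Proof.* Bound the weight by the product of the weights of the pieces. Choose $b-1$ inner segments which connect the clusters. By Lemma 3, the other inner segments cost $C$ each, while the chosen ones and the $2n$ outer segments cost $C/p$ each. Changing the unit of volume gives a factor $L^d$. It remains to use $L^{-d}=p^2L^\epsilon$. ∎

### 2.4. The walk as a system

The integral $\int_0^\infty r^{-\alpha-1}\varphi_r(x)\,dr$ is proportional to $|x|^{-d-\alpha}$, and a fixed fraction of it comes from $r\le|x|$. By (H2), there is therefore $c_\mu>0$ such that, for $x\ne0$,
$$\mu(x)=c_\mu\int_0^\infty\alpha r^{-\alpha-1}j_r(x)\,dr,\qquad j_r(x)=\varphi_r(x)\big(1+e(x)\mathbf 1_{r\le|x|}\big),\qquad e(x)=O(1/|x|).$$
For $R_0$ large, $j_r>0$ when $r\ge R_0$, and the part $r>R_0$ of this integral is at most $\mu(x)$ for all $x\neq0$.

We can thus realise $X$ with jumps $x$ of *label* $r>R_0$ occurring at rate $c_\mu\alpha r^{-\alpha-1}j_r(x)\,dr$, together with unlabelled jumps. Labelled jumps with $x=0$ are allowed. On labelled paths of finite duration, let
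$$\mathbf M^\lambda(F)=\int_0^\infty e^{-\lambda t}\,\mathbb E[e^{-gI_t}F(X_{[0,t]})]\,dt .$$

For $\rho\ge R_0$ we define a system $\mathcal S(\rho,\lambda)$ on $\rho^{-1}\mathbb Z^d$. Its blobs are the paths with no label above $\rho$, shrunk by $\rho$, with their range as support. If $l,l'$ are the local times of two blobs, we set
$$\langle F\rangle=c_\mu\rho^{-\alpha}\mathbf M^\lambda(F;\text{ labels}\le\rho),\qquad U=1-e^{-2g\sum_xl(x)l'(x)},\qquad J_r(x)=\rho^dj_{\rho r}(\rho x).$$
The mesh is $C(\mu)/\rho$. Cutting a path at its labels in $(\rho,L\rho]$ shows that
$$\mathcal S(\rho,\lambda)'=\mathcal S(L\rho,\lambda).$$
We write $z(\rho,\lambda)$ and $\tau(\rho,\lambda)=-\partial_\lambda z(\rho,\lambda)$ for the parameters of this system.

**Lemma 5.** *Take $R_0$ large, then $g$ small. For $\rho\in[R_0,LR_0]$, the function $z(\rho,\cdot)$ takes every value in $[1-p^2,1+p^2]$. The corresponding systems are strongly admissible, with $u\ge c_*$.*

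*Proof.* For $g=0$, a blob is the walk without labels above $\rho$, run for an exponential time of mean $z\rho^\alpha/c_\mu$. For $R_0$ large, its jump rates $\mu_\rho$ satisfy $\sum_x\mu_\rho(x)|x|^2e^{|x|/(4\rho)}\le Cc_\mu\rho^{2-\alpha}$. As in Lemma 3, $\langle e^{c\operatorname{diam}}\rangle\le C$. Hölder's inequality gives the strong form of the first bound in (4) for $\kappa$ small. We also get $\langle t^iw\rangle\le C\tau^i$ for $i\le3$.

These bounds persist for small $g$, uniformly over the relevant compact set of $(\rho,\lambda)$. As $g\to0$ we have $\theta\sim2g\rho^{-d}\tau^2$. The inequality $U\le2g\sum ll'$ gives
$$\|\mathcal E_1\|\le2g\rho^{-d}\langle tw\rangle^2,\qquad\|\mathcal E_2\|\le(2g\rho^{-d})^2\langle t^2w\rangle\langle tw\rangle^2 .\qquad∎$$

## 3. Loss of memory under renormalisation

### 3.1. One step

**Proposition 6.** *The image of an admissible system satisfies the strong form of (4), with $K_0$ independent of $K$. Moreover*
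$$z'=pzH+O_L(u),\tag{5}$$
$$u'=L^\epsilon u\,\big(1-4u\mathsf B+O(u)\big),\tag{6}$$
$$\tau'/z'^2=p^{-1}(\tau/z^2)\big(1-u\mathsf B+O(u)\big).\tag{7}$$

The proof is in Section 4. By (7), $p\tau'/\tau=1+O(p)$.

By (6) and Lemma 3, there is $c_1\in(0,1/2)$, independent of $K$, such that the interval $\mathcal U=[c_1\epsilon,\epsilon/c_1]$ is invariant for the coupling. Outside $\mathcal U$, the coupling moves towards $\mathcal U$ at a geometric rate. Hence the iterates remain admissible as long as $|z_k-1|\le p^2$.

**Lemma 7.** *Consider a family of systems in which $m$ is continuous and strictly monotone in a real parameter. Suppose that $z$ covers $[1-p^2,1+p^2]$, and that the corresponding systems are admissible. Then, for every $n$ and every $\zeta$ in this interval, there is a unique parameter for which the levels $0,\dots,n$ are admissible and $z_n=\zeta$. There is also a parameter for which all levels are admissible.*

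*Proof.* Each $z_k$ is strictly monotone in the parameter, and continuous where the previous levels are admissible. By (5), $z=1\pm p^2$ implies $\pm(z'-1)>p^2$. Induction gives nested compact intervals, the $n$-th of which is mapped by $z_n$ onto $[1-p^2,1+p^2]$. ∎

### 3.2. The linearised step

Let $Z_N$ be the image of $W(v_1,\dots,v_N)\,m^{\otimes N}$ on $N$-tuples of links. Then $Z_2=Z_1\otimes Z_1-\Theta$, where $\Theta$ is the image of $\mathcal E_1$. The measures $Z'_N$ are obtained from the family $(Z_M)_{M\ge1}$ by joining links with jumps. This operation is linear.

An *insertion of order $n$* is a translation invariant positive measure $\sigma$ on objects consisting of:

- $n$ links, and a compact support $S$ containing them;
- a function $f$ of finite families of blobs, with $|f|\le1$, which depends only on the blobs meeting $S$.

It defines signed measures $[\sigma]_N$ on $N$-tuples of links. Put the $n$ links in distinct places among the $N$, in all possible ways. Fill the other places with a family $\omega$ of blobs, which we call *ordinary*. Integrate $f(\omega)W(\omega)$ against $\sigma\otimes m^{\otimes(N-n)}$, and keep only the links.

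A signed measure on $n$ links is regarded as a *constant* insertion, with $f=\pm1$ and with the set of endpoints as support.

Now let the system depend on a parameter, with $\Lambda$ and the jumps fixed, and denote derivatives by a dot. We need two cases: either $m$ is $C^1$ in total variation, or $U$ is multiplied by the parameter. In both, the series over chains can be differentiated term by term, since their free mass decays geometrically in the length.

We say that the derivative has *size* $(M_1,M_2,M_3)$ if there is an insertion $\Xi$ of order 3 such that
$$\dot Z_N=[\dot Z_1]_N-\tfrac12[\dot\Theta]_N+[\Xi]_N\quad\text{for all }N,\tag{8}$$
with $\|\dot Z_1\|\le M_1$, $\|\dot\Theta\|\le M_2$ and $\|\Xi\|\le M_3$.

**Proposition 8.** *If an admissible system has a derivative of size $(M_1,M_2,M_3)$, then its image has a derivative of size $(M_1',M_2',M_3')$, where*
$$\begin{aligned}
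M_1'&\le Cp^{1/5}M_1+C_L(|\dot z|+M_2+M_3),\\
M_2'&\le Cp^{1/5}M_2+C|\dot u|+CM_3+C_LuM_1,\\
M_3'&\le CpM_3+CuM_2+C_Lu^2M_1 .
\end{aligned}\tag{9}$$
*Moreover*
$$\dot z'=pH^2\dot z+O_L(uM_1+M_2+M_3),\tag{10}$$
$$\dot u'=L^\epsilon(1-8u\mathsf B)\,\dot u+O(uM_2+M_3)+O_L(u^2M_1).\tag{11}$$

This is also proved in Section 4.

### 3.3. Contraction

The *skeleton of depth $j$* of a blob of level $n$ is the list of the links of its descendants of depth $j$, together with the labels between them. Both are measured in the units of level $n$. Let $\Sigma_j$ be the image of $\langle\cdot\rangle_n$ under this map.

**Proposition 9.** *Consider two strongly admissible systems with the same lattice and jumps, and with couplings in $\mathcal U$. Suppose that their levels up to $n$ are admissible, and that they have the same $z_n$. Then, on skeletons with $N$ links, their measures $\Sigma_j$ differ in total variation by at most $C_*(j,N)(1-c\epsilon)^n$. For $j=1$, the bound $C_*(1-c\epsilon)^n$ holds with no restriction on $N$.*

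*Proof.* Durations play no role here, so set them equal to 1. Take the disjoint union of the two spaces of blobs, with $U=0$ between them, and the measure
$$m=s\big((1-\beta)m^{(0)}+\beta m^{(1)}\big),\qquad\beta\in[0,1].$$
When $|z-1|\le p^2$, its coupling is at least $c_1\epsilon/3$, and it is admissible if we fix $K=20K_0/c_1^4$.

By Lemma 7 and the implicit function theorem, there is a $C^1$ function $s(\beta)$, with $s(0)=s(1)=1$, which keeps $z_n$ constant. We differentiate in $\beta$. At level 0, the derivative is an insertion of order 1 with measure $|\dot m|(dv)$ and $f=\pm W(v,\cdot)$. By Lemma 11 below, with $q=U(v,\cdot)$, it has size
$$M_i\le C(1+|\dot s|)\,u^{i-1},\qquad i=1,2,3 .$$

At each level, put
$$x=\frac{|\dot z|}u,\qquad y=\frac{|\dot u|}u,\qquad h=\frac{M_1}{\sqrt u}+\frac{M_2}u+c_2\frac{M_3}{u^2},$$
with $c_2$ small and independent of $L$. From (6) and (9)–(11),
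$$x'\ge3x-C_Lh,\qquad y'\le(1-3u\mathsf B)y+Cuh,\qquad h'\le\tfrac12h+C_2y+C_L\sqrt u\,x .$$
Here $C$ and $C_2$ do not depend on $L$, whereas $\mathsf B\ge c\log L$. So for $L$ large, $\mathcal N=\max(y,h/(4C_2))$ satisfies
$$\mathcal N'\le\max\big((1-2u\mathsf B)\mathcal N,\ \tfrac34\mathcal N+C_L\sqrt u\,x\big).\tag{12}$$

Choose $A_L$ such that $x>A_L\mathcal N$ implies $x'\ge2x$. For $\epsilon$ small, (12) shows that it also implies $x'>A_L\mathcal N'$. Since $x_n=0$, we must have $x_k\le A_L\mathcal N_k$ for every $k\le n$. Then (12) gives $\mathcal N_k\le(1-c\epsilon)^k\mathcal N_0$.

At level 0 we have $x_0\ge(|\dot s|/2-1)/u$ and $\mathcal N_0\le C(1+|\dot s|)/\sqrt u$. Hence $x_0\le A_L\mathcal N_0$ forces $|\dot s|\le C$. It follows that $M_1+M_2+M_3\le C_*(1-c\epsilon)^k$ at level $k$.

The part of $\Sigma_j$ with $N$ links is obtained from $Z_N$ at level $n-j$ by multiplying by bounded integrable jump kernels. By (8), its derivative is at most $C_*(j,N)(M_1+M_2+M_3)$ in total variation. For $j=1$, Lemma 4 bounds the sum over all $N$. Integrating over $\beta$ ends the proof. ∎

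### 3.4. Convergence of the skeletons

Write $\rho=RL^k$ with $R\in[R_0,LR_0)$. For $|\zeta-1|\le p^2$, Lemmas 5 and 7 give $\lambda(\rho,\zeta)$ such that $z(\rho,\lambda(\rho,\zeta))=\zeta$. Let $\Sigma_j^{\rho,\zeta}$ be the corresponding skeleton measure. For $b\in[1,L]$, set
$$F_{\rho,b}(\zeta)=z(\rho/b,\lambda(\rho,\zeta))=b^\alpha\,\Sigma_1^{\rho,\zeta}(\text{all labels}\le1/b).$$
Convergence *at a power rate* will mean convergence with error at most $C_*\rho^{-c_*}$.

**Proposition 10.** *As $\rho\to\infty$, each $\Sigma_j^{\rho,\zeta}$ converges weakly to a rotation invariant limit, and $F_{\rho,b}(\zeta)$ converges at a power rate, uniformly in $(b,\zeta)$. The limits do not depend on $\mu$ or $g$.*

*Proof.* Take two scales $\rho,\tilde\rho\ge\rho_1$, possibly for different $(\mu,g)$. Let $n=\lfloor c_*\log\rho_1\rfloor$ with $c_*$ small. For $\rho_1$ large, the tuned systems at scales $\rho/L^n$ and $\tilde\rho/L^n$ are strongly admissible, have couplings in $\mathcal U$, and have mesh $a\le C_*L^n/\rho_1$.

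We compare each of them with a reference system having the same lattice and jumps. Its blobs are the points of $\Lambda$, with measure $s\,dx$, duration 1, and a unit ball as support. Its interaction is $U(x,y)=\epsilon\psi(x-y)$, where $\psi$ is a fixed radial Lipschitz probability density supported in the unit ball. Enlarging $K_0$ if necessary, it is strongly admissible, and $u\in\mathcal U$. We tune $s$ so that $z_n=\zeta$. By Proposition 9, it remains to compare the two reference systems. Call their parameters $s\le\tilde s$.

A reference blob of level $n$ is a labelled chain of $N$ points. Put the first point at $0$, and spread each of the others uniformly over its lattice cell. The functions $\log\varphi_r$ and $\log(1-\epsilon\psi)$ are uniformly Lipschitz, so the ratio of the two densities is $(\tilde s/s)^Ne^{O(aN^2)}$. On $\{N\le a^{-1/4}\}$, the second measure is therefore at least $1-C\sqrt a$ times the first.

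The two measures have the same total mass, and $\langle N\rangle_n\le2(2/p)^n$. Hence they differ in total variation by at most $C(2/p)^na^{1/4}$, which is a negative power of $\rho_1$.

This proves the statement on $F_{\rho,b}$. It also proves the Cauchy property of $\Sigma_j^{\rho,\zeta}$, since the number of links has mean at most $2(2/p)^j$. The same comparison applies to a reference system and a rotated copy of it, which gives the rotation invariance. ∎

## 4. Proofs of Propositions 6 and 8

### 4.1. First order estimates

Let $\ell(\Theta)$ be the mass of $G(e_2^--e_1^+)\,\Theta(de_1,de_2)$, where $e_1,e_2$ are the two links. Define $\ell(\dot\Theta)$ in the same way. By Lemma 3, $\ell(\Theta)=O(u)$ and $\ell(\dot\Theta)=O(M_2)$.

We expand products of factors $1-U$ with the Bonferroni inequalities. A term with one edge is a diagram containing $\mathcal E_1$. A term with two distinct edges contains either $\mathcal E_2$ or two copies of $\mathcal E_1$. So Lemma 4 gives
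$$z'=pzH-pH^2\ell(\Theta)+O_L(u^2),\qquad\theta'=L^\epsilon(pH)^4\theta+O_L(u^2).\tag{13}$$
This proves (5), and shows that $u'=L^\epsilon u+O_L(u^2)$.

We next check the strong form of (4). By Lemma 3, $\langle e^{\kappa_1\operatorname{diam}}\rangle'\le C$. For $\kappa$ small, Hölder's inequality gives $\langle e^{\kappa\operatorname{diam}}\rangle'\le3/2$.

Since $w_L\le1+w/\sqrt L$, we have $\|\mathcal E_1\|_L\le(2+K/\sqrt L)u$. The bound $U'\le\sum U$ and Lemma 4 give
$$\|\mathcal E_1'\|\le C\|\mathcal E_1\|_L,\qquad\|\mathcal E_2'\|\le Cp\|\mathcal E_2\|+C\|\mathcal E_1\|_L^2 .$$
Under the free measure the durations are independent, so
$$\langle t^3\rangle'\le C\big(p^{-1}\langle t^3\rangle+p^{-2}\tau\langle t^2\rangle+p^{-3}\tau^3\big).$$
These constants do not depend on $K$. Together with (7), proved next, they give the strong form of (4) for $L$ large.

### 4.2. Proof of (7)

Given a chain, $W$ is the probability that $\xi=0$, where $\xi$ is a sum of independent Bernoulli variables with parameters $U(v_i,v_j)$. Thus $W-1+\sum U$ is the mean of $(\xi-1)_+$. Since $(\xi-1)_+^{3/2}\le\xi(\xi-1)$, Hölder's inequality shows that replacing $W$ by $1-\sum U$ changes $\tau'$ by $O_L(\tau u^{4/3})$.

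Now mark the blob whose duration is counted. It lies before the edge, after it, between its two blobs, or it is one of these two blobs.

In the third case, integrating over the position of the marked blob gives $G*G(h)$, where $|h|$ is at most the sum of the diameters of the edge and the blob. By Lemma 3, this case contributes $\tau\theta\mathsf B+O(\tau u)$. The fourth case contributes $O(\tau u)$, by Cauchy–Schwarz and the bound on $\mathcal E_2$. Therefore
$$\tau'=pH^2\tau\big(1-2H\ell(\Theta)-\theta\mathsf B+O(u)\big).$$
By (13), $z'^2=(pzH)^2(1-2H\ell(\Theta)+O(u))$. Since $\theta\mathsf B=u\mathsf B+O(u)$, we obtain (7).

### 4.3. Reduction of insertions

Two sums of insertions are *equivalent* if they define the same measures for every $N$. Given a function $q$ on blobs with values in $[0,1]$, let $\omega_q$ be the random subfamily of $\omega$ in which each $v$ is kept independently with probability $q(v)$.

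**Lemma 11.** *Let $\sigma$ be an insertion of order 1 or 2. Suppose that each of its objects has $f(\omega)=\mathbb E[F(\omega_q)]$, where $|F|\le1$ and $q$ vanishes on the blobs which miss the support. Both $F$ and $q$ may depend on the object.*

1. *If the order is 2, then $\sigma$ is equivalent to the constant insertion $f(\emptyset)\sigma$, plus an insertion of order 3 with measure $2\sigma\,q(v)m(dv)$.*
2. *If the order is 1, then $\sigma$ is equivalent to the sum of the constant insertions $f(\emptyset)\sigma$ and $(f(v)-f(\emptyset))\sigma\,m(dv)$, plus an insertion of order 3 with measure at most*
$$4\sigma\,q(v)\big(q(v')+U(v,v')\big)m(dv)m(dv').$$

*Proof.* In case 1, $|f(\omega)-f(\emptyset)|\le2\sum_{v\in\omega}q(v)$. So $f(\omega)-f(\emptyset)=\sum_{v\in\omega}2q(v)\tilde f(\omega)$ with $|\tilde f|\le1$. Add the link and the support of $v$ to the object. This gives an insertion of order 3, with the function $\omega\mapsto\tilde f(\omega\cup v)W(v,\omega)$. That function is bounded by 1, and depends only on the blobs meeting the enlarged support.

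In case 2, the remainder $f(\omega)-f(\emptyset)-\sum_{v\in\omega}(f(v)-f(\emptyset))$ is the expectation of the same expression for $F$ and $\omega_q$. The latter vanishes if $|\omega_q|\le1$, and is otherwise at most $2|\omega_q|$ in absolute value. So the remainder is bounded by $2\sum_{v\ne v'}q(v)q(v')$, and we add $v$ and $v'$ to the object as before.

The linear term is an insertion of order 2, with measure at most $2\sigma\,q(v)m(dv)$ and function $\pm W(v,\cdot)$. We apply case 1 to it, with $U(v,\cdot)$ in place of $q$. ∎

### 4.4. Proof of (9) and (10)

Substitute (8) into the linear formula for $\dot Z'_N$. The links of each insertion are distributed among $n\le3$ chains. Let $\omega_0$ be the family of ordinary blobs of these chains. All the other chains are ordinary blobs of the new level.

We thus get an insertion of order $n$ at the new level. Its measure is a diagram, and its function is
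$$f'(\omega')=W(\omega_0)\,W(\omega_0,\omega)\,f(\omega_0\cup\omega),$$
where $\omega$ is the family of descendants of depth 1 of $\omega'$.

If the insertion is $\Xi$, call a new blob *near* when one of its descendants of depth 1 meets the support $S$. If the insertion is constant, no blob is near. Put $q(V)=1$ if $V$ is near, and $q(V)=1-W(\omega_0,V)$ otherwise. Let $F=f'$ on families of near blobs, and $F=0$ on other families.

Lemma 11 now applies when $n\le2$. It puts $\dot Z'$ in the form (8). Indeed, the cases $N=1,2$ identify the constant terms, after symmetrisation, as $\dot Z_1'$ and $-\dot\Theta'/2$.

To estimate the result, use $U'\le\sum U$ and
$$q(V)\le\sum_{v\in V}\Big(\mathbf 1_{v\text{ meets }S}+\sum_{v'\in\omega_0}U(v,v')\Big),$$
where the indicator is present only for $\Xi$. Every term is then a connected diagram with at most two edges.

We include in the cluster $\Xi$ each blob required to meet $S$, together with the edge attached to it, if there is one. By (4), this costs a factor $C(1+\operatorname{diam}S)^d$, multiplied by $u$ if there is an edge. There are at most two such blobs, and
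$$(1+\operatorname{diam}S)^{2d}\,w_L(S)\le Cw(S).$$
Lemma 4 therefore gives the following bounds on the norms.

| coming from | to $\dot Z_1'$ | to $\dot\Theta'$ | to $\Xi'$ |
|---|---|---|---|
| $\dot Z_1$ | $\mathcal L_1+C_LuM_1$ | $C_LuM_1$ | $C_Lu^2M_1$ |
| $\dot\Theta$ | $C_LM_2$ | $\mathcal L_2+C_LuM_2$ | $(Cu+C_Lu^2)M_2$ |
| $\Xi$ | $C_LM_3$ | $(C+C_Lu)M_3$ | $(Cp+C_Lu)M_3$ |

The entries $CuM_2$, $CM_3$ and $CpM_3$ are the cases $(n,b)=(3,2)$, $(2,1)$ and $(3,1)$ of Lemma 4. The quantities $\mathcal L_1$ and $\mathcal L_2$ are the norms of the terms without edges, for which we use cancellations.

The first of these terms is $p\,\dot\pi*\mathbf H*\mathbf H$. Since $\dot\pi$ is even, replacing it by $\dot z\delta_0$ produces a symmetric second difference of $\mathbf H*\mathbf H$. This is a convolution of two first differences of $\mathbf H$. By Lemma 3,
$$\mathcal L_1\le Cp^{-1}|\dot z|+Cp^{1/5}M_1 .$$
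The second term is $\dot\Theta$, convolved with $\mathbf H$ at each of its four endpoints and multiplied by $L^\epsilon p^4$. Move three of the endpoints onto the fourth, one at a time. By Lemma 3,
$$\mathcal L_2\le C|\dot\theta|+Cp^{3/5}M_2 .$$
Since $\dot\theta=z^4\dot u+O(uM_1)$, this proves (9). The first column of the table gives (10).

### 4.5. Proof of (11)

We have $\dot u'=\dot\theta'/z'^4-4u'\dot z'/z'$. We treat the three terms of (8) separately.

By the table, $\Xi$ contributes $O(M_3)$ to $\dot u'$.

The term $\dot Z_1$ contributes $pH^2\dot z+O_L(uM_1)$ to $\dot z'$. In its leading contribution to $\dot\theta'$, its link lies on one of the four outer segments of an edge. This gives $4L^\epsilon(pH)^4\theta\dot z\int G+O_L(u^2M_1)$. Since $H=1+z\int G$, the contribution to $\dot u'$ is
$$-4L^\epsilon u\dot z/z+O_L(u^2M_1).\tag{14}$$

The term $\dot\Theta$ contributes $-pH^2\ell(\dot\Theta)+O_L(uM_2)$ to $\dot z'$. For $\dot\theta'$ we expand to first order in the edges, with error $O_L(u^2M_2)$. After factoring out $L^\epsilon(pH)^4$, the term without edges is $\dot\theta$, and each term with one edge has a minus sign.

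Call such a term a *bubble* if two inner segments join $\dot\Theta$ to the edge. Integrating over the relative position of these two clusters gives $G*G(h)$, where $|h|$ is at most the sum of their diameters. So a bubble equals $\dot\theta\theta\mathsf B+O(uM_2)$. The terms with one edge are the following, each up to $O(uM_2)$.

- *The links of $\dot\Theta$ lie on different chains, and the edge joins these chains.* On each chain the edge comes before or after the link. This gives four bubbles.
- *The links lie on different chains, and the edge lies within one of them.* For each of the two chains, the edge straddles the link, precedes it or follows it. This gives two bubbles and $4H\dot\theta\,\ell(\Theta)$.
- *Both links lie on one of the two chains, and the edge joins it to the other.* The edge is attached between the links, before them or after them. This gives two bubbles and $4H\theta\,\ell(\dot\Theta)$.

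The contribution of $\dot\Theta$ to $\dot\theta'$ is therefore
$$L^\epsilon(pH)^4\Big[\dot\theta-8\dot\theta\theta\mathsf B-4H\dot\theta\,\ell(\Theta)-4H\theta\,\ell(\dot\Theta)+O(uM_2)\Big].$$
By (13), division by $z'^4$ cancels the third term, and $-4u'\dot z'/z'$ cancels the fourth, both up to $O(uM_2)$. What remains in $\dot u'$ is
$$L^\epsilon z^{-4}\dot\theta\,(1-8u\mathsf B)+O(uM_2).$$
Add (14) and use $\dot u=z^{-4}\dot\theta-4u\dot z/z$. This gives (11) and ends the proof of Proposition 8.

### 4.6. Proof of (6)

Replace $U$ by $sU$, for $0<s\le1$. The system remains admissible, with coupling $su$ and the same $\mathsf B$. Its derivative in $s$ is an insertion of order 2, with measure $\mathcal E_1/2$ and function $-W(\{v,v'\},\cdot)$, where $W$ is computed with $sU$.

By Lemma 11, this derivative has size $(0,Ku,Cu^2)$. So (11) gives
$$\frac{du'}{ds}=L^\epsilon u\,(1-8su\mathsf B)+O(u^2).$$
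Integrating from $0$ to $1$ gives (6) and ends the proof of Proposition 6.

## 5. The exponents and the limit process

### 5.1. The critical point

For a given $R$, let $\lambda_*$ be a parameter for which $\mathcal S(\rho,\lambda_*)$ is admissible for all $\rho=RL^k$ (Lemma 7). Then $c_\mu\chi(\lambda_*)\ge\rho^\alpha/2$ for all these $\rho$, so $\chi(\lambda_*)=\infty$.

By the last bound in (4), $\langle e^{-t/\tau}\rangle\le1-c$. Cut a path at all its labels above $\rho$, and drop the interaction between the pieces. Summing a geometric series gives, for $\tau=\tau(\rho,\lambda_*)$ and $b\ge1$,
$$\chi(\lambda_*+1/\tau)\le C_*\rho^\alpha,\qquad\mathbf M^{\lambda_*+1/\tau}(\text{some label}>b\rho)\le C_*\rho^\alpha b^{-\alpha}.\tag{15}$$
Since $\tau\to\infty$, we conclude that $\lambda_*=\lambda_c$ for every $R$.

From now on $\lambda=\lambda_c$, and all estimates are uniform in $R$. The first bound in (15), applied at scale $\rho/L^j$, shows that at scale $\rho$
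$$\big\langle\mathbf 1\{t\le\tau(\rho/L^j)\}\big\rangle\le C_*p^j.\tag{16}$$
Thus $t/\tau$ is tight in $(0,\infty)$.

### 5.2. The exponents

We have $F_{\rho,b}'=\tau(\rho/b,\lambda)/\tau(\rho,\lambda)$ at $\lambda=\lambda(\rho,\zeta)$. The measure $\langle\cdot\rangle$ at a smaller scale is a constant multiple of a restriction of the one at a larger scale. Hence (4) and (7) give
$$c_L\le F'_{\rho,b}\le C_L,\qquad|F''_{\rho,b}|\le C_L,\qquad F'_{\rho,L}\le2p .$$
By interpolation, Proposition 10 implies that $F'_{\rho,b}$ also converges uniformly at a power rate.

The maps $F_{\rho,L}$ are contractions of $[1-p^2,1+p^2]$, and $z(\rho/L)=F_{\rho,L}(z(\rho))$. So $z(\rho)$ converges at a power rate to the fixed point $z_*$ of their limit.

Therefore $\log\tau(\rho)-\log\tau(\rho/b)$ converges at a power rate, uniformly in $b\in[1,L]$. The limit is bounded and additive in $\log b$, so it equals $D\log b$ for some $D$ independent of $(\mu,g)$. Summing the errors over geometric scales, we get
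$$\tau(\rho)\sim\tau_*\rho^D,\qquad0<\tau_*<\infty.\tag{17}$$
We set $\nu=1/D$ and $\gamma=\alpha/D$.

Since $u_k\in\mathcal U$ for large $k$, taking logarithms in (6) shows that the Cesàro means of $4u_k\mathsf B_k$ are eventually $\epsilon\log L+O(\epsilon)$. Then (7) gives
$$D=\alpha-\frac\epsilon4+O\Big(\frac\epsilon{\log L}\Big).\tag{18}$$
In particular $\gamma>1$. Once (1) is proved, $\gamma$ cannot depend on $L$. Since $L$ can be taken arbitrarily large as $\epsilon\to0$, (18) will then imply (3).

### 5.3. Convergence of the blobs

The measures $\langle\cdot\rangle$ at $\lambda_c$ and at $\lambda(\rho,z_*)$ are ordered, and their masses differ by $o(1)$. So the skeletons at $\lambda_c$ converge, by Proposition 10.

To recover time, let $n_j(v)$ be the number of descendants of depth $j$ of $v$.

**Lemma 12.** *At every level $k\ge j$, $\big\langle(t/\tau-n_j/\langle n_j\rangle)^2\big\rangle\le C2^{-j}$.*

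*Proof.* Let $n$ count the descendants at level $k-j$. From that level on, $n$ is another possible duration, so it satisfies the last bound in (4), and (7).

Put $h=t/\tau-n/\langle n\rangle$ and $\bar h(V)=p\sum_ih(v_i)$. Since $\langle h\rangle=0$, domination by the free measure gives $\langle\bar h^2\rangle'\le2p\langle h^2\rangle$.

On the other hand, $\bar h=b_1t/\tau'-b_2n/\langle n\rangle'$, with $b_1\ge1/2$ and $b_1-b_2=\langle\bar h\rangle'$. Hence
$$\langle h'^2\rangle'\le C\langle\bar h^2\rangle'\le\tfrac12\langle h^2\rangle,$$
and we iterate. ∎

For a blob at scale $\rho$, let $\Gamma=(X_{st}/\rho)_{s\in[0,1]}$. Let $\Gamma_{i,j}$ be the step function which visits the points $v^-$ of the descendants $v$ of depth $i$, and spends at each a time proportional to $n_j(v)$. It is a function of the skeleton of depth $i+j$.

Fix a small $\delta>0$. Call a descendant of depth $i$ *bad* if its diameter, in the units of $\Gamma$, exceeds $\delta$, or if at its own level
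$$|t/\tau-n_j/\langle n_j\rangle|>\delta\,t/\tau .$$
If no descendant is bad, then $\Gamma$ and $\Gamma_{i,j}$ are within $C\delta$ of each other in the complete Skorokhod metric.

For $\phi\ge0$, the sum of $\phi$ over the descendants of depth $i$ has mean at most $(2/p)^i\langle\phi\rangle$. By (4), (16) and Lemma 12, for large $\rho$,
$$\langle\text{number of bad descendants}\rangle\le C\delta^{-2}(2L^{\alpha-2})^i+(2/p)^i\,o_j(1).\tag{19}$$
This tends to $0$ as $j\to\infty$ and then $i\to\infty$.

The numbers $\langle n_j\rangle$ converge, by uniform integrability. The limiting labels have densities, so $n_j$ and $\Gamma_{i,j}$ are almost everywhere continuous functions of the skeleton. It follows that the image of $\langle\cdot\rangle$ under $(t/\tau,\Gamma)$ converges weakly on $(0,\infty)\times D([0,1])$. The limit is nonzero, isotropic, and independent of $(\mu,g)$.

### 5.4. The process $Y$

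Let $\mathbf N_\rho$ be the image of $c_\mu\rho^{-\alpha}\mathbf M^{\lambda_c}$ under $(t/\tau(\rho),\Gamma)$, with no restriction on the labels. For each $b$, the part with labels at most $b\rho$ converges, by Section 5.3 and (17). By (15), $e^{-t}\mathbf N_\rho$ therefore converges weakly to a finite universal measure $e^{-t}\mathbf N$.

Replacing $\rho$ by $b\rho$ shows that the map $(t,\Gamma)\mapsto(b^Dt,b\Gamma)$ sends $\mathbf N$ to $b^{-\alpha}\mathbf N$. Hence there are a constant $A_0>0$ and an isotropic process $Y$ such that
$$\mathbf N(F)=A_0\int_0^\infty t^{\gamma-1}\,\mathbb E[F(t,t^\nu Y)]\,dt.\tag{20}$$

We now show that the increments of $Y$ are not stationary. For $\phi$ continuous on $[0,1]$, let
$$\mathcal J_b(\phi)=\sum_s\phi(s)\mathbf 1\{|\Gamma(s)-\Gamma(s-)|>b\}.$$
Cutting the path at the jump gives
$$\mathbf N_\rho\big(e^{-t}\mathcal J_b(\phi)\big)=\frac{\rho^\alpha}{c_\mu}\sum_{|x|>b\rho}\mu(x)\;\mathbf N_\rho^{\otimes2}\Big(e^{-t_1-t_2}\,\phi\big(\tfrac{t_1}{t_1+t_2}\big)\,W_x\Big).$$
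Here $W_x\in[0,1]$ is the interaction weight between the two pieces. It equals 1 when the sum of their diameters is less than $b$.

Cutting at two jumps bounds the second moment of $\mathcal J_b(\phi)$ uniformly in $\rho$. So we may let $\rho\to\infty$, for all but countably many $b$. Letting $b\to\infty$ along such values, we obtain
$$b^\alpha\,\mathbf N\big(e^{-t}\mathcal J_b(\phi)\big)\longrightarrow c_*\int_0^1\phi(s)\,\big(s(1-s)\big)^{\gamma-1}ds .$$
If $Y$ had stationary increments, the left side would be proportional to $\int_0^1\phi$ for every $b$. This is impossible since $\gamma>1$.

## 6. Exponential moments at fixed time

It remains to show that the densities in $t$ converge locally uniformly. At level $k$, define
$$\Phi_k(s)=\sum_y\sup_\omega\big|\big\langle\mathbf 1_{v^+-v^-=y}\;e^{ist(v)}\,W(v,\omega)\big\rangle_k\big|,$$
where $\omega$ runs over all finite families of blobs of level $k$.

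**Lemma 13.** *$\Phi_k(s)\le C_*(1+|s|\tau_k)^{-2/3}$.*

*Proof.* **Step 1.** We show that
$$\Phi_{k+1}\le Cp\,\Phi_k+(1+Cp)\,\Phi_k^2.\tag{21}$$
For chains of at most two blobs, integrate first over $v_1$ with its endpoints fixed. This gives $Cp\Phi_k$.

For longer chains, split the factor $1-U(v_1,v_2)$ into its two terms. In the first, the integrals over $v_1$ and $v_2$ factorise once their endpoints and the other blobs are fixed. This gives $(1+Cp)\Phi_k^2$. In the second, integrate first over $v_3$, which gives $Cu\Phi_k$.

**Step 2.** Let $\zeta=\langle e^{ist}\rangle_k/z_k$. We show that if $|1-\zeta|\ge c_3p$, then $\Phi_{k+1}(s)\le1-c$, where $c$ depends only on $c_3$ and $d$.

Let $\mathbf F$ be $p$ times the free measure on chains started at $0$, normalised per unit volume. Its mass is $1+O(p)$. Let $\mathbf F_y$ be its restriction to displacement $y$. Define the *deficit* of a positive measure $\sigma$ as $\sigma(1)-|\sigma(e^{ist})|$. The deficit is nonnegative and superadditive.

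Since $0\le W\le1$ and $(\cos)_+\le(1+\cos)/2$,
$$\Phi_{k+1}\le\mathbf F(1)-\tfrac12\sum_y\operatorname{deficit}(\mathbf F_y).$$
With $q=z\int J$, we have $|\mathbf F(e^{ist})|\le\mathbf F(1)(1-q)/|1-q\zeta|$, and
$$|1-q\zeta|^2\ge(1-q)^2+q^2|1-\zeta|^2 .$$
So $\mathbf F$ has deficit at least $c$.

Split a chain at its first label above $L/2$. The first piece has a measure $\mathbf F^{(1)}\le\mathbf F$, of mass at least $c$. The second piece has measure $\mathbf F$. By Lemma 3, we can restrict both pieces to displacements at most $CL$, keeping half of the mass of the first and half of the deficit of the second.

If $|y|\le L$, the jump between the restricted pieces has kernel at least $cpL^{-d}$. So, as a measure on durations, $\mathbf F_y$ dominates $ca_0^dL^{-d}$ times the convolution of the two restricted measures. Its deficit is thus at least $ca_0^dL^{-d}$. Summing over $|y|\le L$ proves the claim.

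**Step 3.** By (4), there is $c_4>0$ such that $|1-\zeta|\ge|s|\tau_k/2$ whenever $|s|\tau_k\le c_4$. Step 2 therefore applies at the largest $k$ with $|s|\tau_k\le c_4$. If there is no such $k$, it applies at $k=0$, since for $g$ small the duration at level 0 is close in total variation to an exponential variable.

Once $\Phi_k\le1-c$, (21) gives $\Phi_{k+j}\le C_L(Cp)^j\Phi_k$.

Finally, $\Phi_0(s)\le C_*/|s|$. Indeed, for every $\omega$, the weight of a path is a nonincreasing function of its first holding time, and we can integrate by parts in that variable. Since $\tau_{k+1}/\tau_k\le2/p$ and $Cp\le(p/2)^{2/3}$, the lemma follows. ∎

### End of the proof of Theorem 1

Let $f_k$ be the density of $t/\tau_k$ under $\langle\cdot\rangle_k$. By Lemma 13 and Plancherel's formula, $\|f_k\|_2\le C_*$. Since $D<\alpha$, (17) gives $\varrho<1$ such that $p\tau_{k+1}/\tau_k\le\varrho$ for large $k$. Separating the chains which consist of a single blob, we get
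$$\|f_{k+1}\|_\infty\le\varrho\|f_k\|_\infty+C_*\|f_k\|_2^2 .$$
Hence the $f_k$ are uniformly bounded.

For a function $\phi\ge0$ on blobs, let $[\phi]_k$ be the supremum of the density of $t/\tau_k$ under $\langle\phi\,\cdot\rangle_k$. If $\phi'(V)\le\sum_i\phi(v_i)$, the same separation gives
$$[\phi']_{k+1}\le\varrho\,[\phi]_k+C_*\langle\phi\rangle_k.\tag{22}$$

This has two consequences. First, $[n_j]_k$ is bounded in $k$, so the blobs with many descendants of depth $j$ contribute uniformly little to the density. Second, the blobs with a bad descendant contribute at most $C_*\varrho^i$, plus $C_*$ times the right side of (19). So, for a bounded Lipschitz function $F$, we can replace $F(\Gamma)$ by a bounded function of a skeleton, with an error in the density which is uniformly small.

Let $\Psi$ be a function of the skeleton of depth $j$, with $|\Psi|\le1$. We may take $j$ as large as we wish. Consider the part of $\langle\Psi\,\cdot\rangle_k$ with $N$ descendants of depth $j$. Put $n=\lfloor(N-1)/2\rfloor$ and $U_l=U(v_{2l-1},v_{2l})$. Inside $W$, expand
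$$\prod_{l\le n}(1-U_l)=\sum_{l\le n}(-1)^{l-1}U_1\cdots U_{l-1}\prod_{l<l'\le n}(1-U_{l'})\;+\;(-1)^nU_1\cdots U_n .$$

In the $l$-th term, $v_{2l-1}$ and $v_{2l}$ do not interact with each other. The Fourier transform of this term in $t/\tau_k$ is therefore at most
$$C_*(j,N)\,\Phi_{k-j}(s/\tau_k)^2\le C_*(j,N)(1+|s|)^{-4/3}.$$
So these terms have densities which are equicontinuous as $k$ varies.

In the last term, each edge costs a factor $Cu$, and $v_N$ belongs to no edge. Using the bound on $f_{k-j}$ for $v_N$, the density of this term is at most
$$C_*\,p^j(\tau_k/\tau_{k-j})\,2^N(Cu)^n .$$
The sum of these bounds over $N$ is at most $C_*\varrho^j$.

Thus the densities of $t/\tau$ under $\langle F(\Gamma)\,\cdot\rangle$ are equicontinuous as $\rho\to\infty$, up to errors which are arbitrarily small in the uniform norm. We apply this at scale $b\rho$. The paths with a label above $b\rho$ contribute at most $C_*b^{-\alpha}$ to the density of $e^{-t}\mathbf N_\rho$, by the geometric series used for (15) and the bound on $f_k$.

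The density of $t$ under $F(\Gamma)\mathbf N_\rho$ is continuous, and this measure converges weakly by Section 5.4. We conclude that the densities converge locally uniformly on $(0,\infty)$. By (20), with $\tau=\tau(\rho)$, this reads
$$c_\mu\rho^{-\alpha}\,\tau\,e^{-\lambda_c\tau t}\,\mathbb E\big[e^{-gI_{\tau t}}F(X_{\tau t\,\cdot}/\rho)\big]\longrightarrow A_0\,t^{\gamma-1}\,\mathbb E[F(t^\nu Y)] .$$

Given $T\to\infty$, take $\rho=(T/\tau_*)^\nu$ and $t=T/\tau(\rho)$, which tends to 1 by (17). The choice $F=1$ gives (1). A general $F$ gives (2), with $B=\tau_*^{-\nu}$. The properties of $Y$ and the expansion (3) were obtained in Section 5. ∎

## References

[ACG] A. Abdesselam, A. Chandra, G. Guadagni. Rigorous quantum field theory functional integrals over the $p$-adics I: anomalous dimensions. arXiv:1302.5971.

[BBS] R. Bauerschmidt, D. C. Brydges, G. Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. *Comm. Math. Phys.* 337 (2015).

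[BS] P. M. Bleher, Ya. G. Sinai. Investigation of the critical point in models of the type of Dyson's hierarchical models. *Comm. Math. Phys.* 33 (1973).

[BMS] D. C. Brydges, P. K. Mitter, B. Scoppola. Critical $(\Phi^4)_{3,\epsilon}$. *Comm. Math. Phys.* 240 (2003).

[CLM] F. Castell, C. Laurent, C. Mélot. Exponential moments of self-intersection local times of stable random walks in subcritical dimensions. arXiv:1205.4917.

[FMN] M. E. Fisher, S. Ma, B. G. Nickel. Critical exponents for long-range interactions. *Phys. Rev. Lett.* 29 (1972).

[dG] P.-G. de Gennes. Exponents for the excluded volume problem as derived by the Wilson method. *Phys. Lett. A* 38 (1972).

[HS] T. Hara, G. Slade. Self-avoiding walk in five or more dimensions I. The critical behaviour. *Comm. Math. Phys.* 147 (1992).

[HH] K. Hattori, T. Hattori. Self-avoiding process on the Sierpinski gasket. *Probab. Theory Related Fields* 88 (1991).

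[He] M. Heydenreich. Long-range self-avoiding walk converges to $\alpha$-stable processes. *Ann. Inst. H. Poincaré Probab. Statist.* 47 (2011).

[Hu] T. Hutchcroft. Critical long-range percolation I–III. Preprints (2025).

[LSW] M. Lohmann, G. Slade, B. C. Wallace. Critical two-point function for long-range $O(n)$ models below the upper critical dimension. *J. Stat. Phys.* 169 (2017).

[MS] P. K. Mitter, B. Scoppola. The global renormalization group trajectory in a critical supersymmetric field theory on the lattice $\mathbb Z^3$. *J. Stat. Phys.* 133 (2008).

[O] OpenAI. Mass and covering exponents for fixed-length honeycomb walks. Preprint (2026), github.com/openai/math.

[S] G. Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. *Comm. Math. Phys.* 358 (2018).
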